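# Long-range order in arbitrary O(n) ferromagnets, without reflection positivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the classical O(n) model, for every n ≥ 2, orders at low temperature in dimension d ≥ 3 for arbitrary ferromagnetic pair couplings, provided the nearest-neighbour couplings are bounded below. No periodicity, finite range or upper bound is assumed. We also prove that randomly diluted O(n) ferromagnets, including the Heisenberg model, break their symmetry at every density above the percolation threshold. Finally, we determine, in every dimension, which ferromagnets with couplings comparable to a power law are magnetized at low temperature.

## 1. Introduction

Fix $n\ge2$. A *ferromagnet* is a finite graph $(V,E)$ with couplings $J_f>0$, $f\in E$, together with the probability measure

$$\mu(d\sigma)\propto\exp\Big(\sum_{f=uv\in E}J_f\,\sigma_u\cdot\sigma_v\Big)\prod_{u\in V}d\sigma_u ,\qquad \sigma_u\in\mathbb S^{n-1}.$$

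Here $d\sigma_u$ is the uniform measure, and the inverse temperature is included in $J$. We write $\langle\cdot\rangle$ for expectation under $\mu$.

Biskup and Crawford [5] showed that an antialigning interaction of order $|x-y|^{-s}$, with $d<s\le d+2$, destroys the magnetization. They left open whether order survives for larger $s$, noting that reflection positivity, the principal tool for proving order, seems to fail.

This obstacle is present even without competing forces. For $n\ge3$ it has not been known that order survives the addition of a general *aligning* interaction of the kind they consider. Nor has order been known for nearest-neighbour couplings that vary arbitrarily in $[\beta,2\beta]$. This paper removes the obstacle for all ferromagnetic pair interactions.

### 1.1 Previous results

**All n.** Fröhlich, Simon and Spencer [12] proved long-range order for the homogeneous nearest-neighbour model on tori of dimension $d\ge3$. Fröhlich, Israel, Lieb and Simon [10] extended this to reflection-positive couplings, including certain long-range ones in $d=1,2$; see [4] for a survey. Han [19] recently treated heat-kernel and other positive-definite nearest-neighbour weights on the torus. All these proofs need exact lattice symmetries.

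Balaban's renormalization group [3] avoids reflection positivity. It occupies a long series of papers and treats the translation-invariant short-range model.

**n = 2.** There are several other proofs for the XY model [13, 16, 21], and Ginibre's inequality [17] makes its correlations monotone in the couplings. Long-range models were treated by Kunz and Pfister [22], and supercritical percolation clusters by Dario and Garban [8]. For $n\ge3$ this monotonicity is a well-known open problem (see, for example, [15]).

**Anisotropic models.** Garban and de Montgolfier [14, Section 8] obtain order in $d\ge3$, allowing inhomogeneous couplings, for Heisenberg models with an easy-plane anisotropy. The broken symmetry is then abelian, and the isotropic model is excluded.

To my knowledge, Theorems 1–4 below are new for every $n\ge3$.

### 1.2 Results

**Theorem 1 (arbitrary couplings).** *Let $d\ge3$. There are $c,C>0$, depending only on $d$ and $n$, with the following properties.*

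*(a) Take any ferromagnet whose vertex set contains a cube $\Lambda\subset\mathbb Z^d$, with $J_{xy}\ge\beta$ for nearest neighbours in $\Lambda$. Then for all $x,y\in\Lambda$ and $0<\delta\le2$,*

$$\mu(|\sigma_x-\sigma_y|>\delta)\le Ce^{-c\beta\delta^2},\qquad \langle\sigma_x\cdot\sigma_y\rangle\ge1-\frac C\beta .$$

*(b) Take any couplings $J_{xy}\ge0$ on $\mathbb Z^d$ with $\sum_yJ_{xy}<\infty$ for each $x$, and $J_{xy}\ge\beta$ for nearest neighbours. For each unit vector $\hat e$ there is a Gibbs measure with $\langle\sigma_x\cdot\hat e\rangle\ge1-C/\beta$ for every $x$.*

For the next theorem, let $\omega_e\in[0,\infty)$ be i.i.d. on the nearest-neighbour pairs of $\mathbb Z^d$, and let $J_e=\beta\omega_e$. Let $M_\beta(\omega)$ be the supremum of $|\langle\sigma_0\rangle|$ over all Gibbs measures. Write $p_c$ and $\vartheta(p)$ for the critical point and the percolation probability of bond percolation.

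**Theorem 2 (random and diluted couplings).** *Let $d\ge3$ and $p_+:=\mathbb P(\omega_e>0)>p_c$. Then*

$$\lim_{\beta\to\infty}\mathbb E M_\beta=\vartheta(p_+)>0 .$$

*For each sufficiently large $\beta$, there is almost surely a Gibbs measure that is not rotation invariant.*

The threshold is sharp, since all clusters are finite when $p_+<p_c$. The Ising analogue is due to Chayes, Chayes and Fröhlich [7].

Next let $J_{xy}=\beta K_{y-x}$, where $K\ge0$ is even and summable on $\mathbb Z^d\setminus\{0\}$. As in [5], the spontaneous magnetization $m_\star$ is the right derivative of the pressure at zero external field.

**Theorem 3 (translation-invariant couplings).** *With constants depending on $K$, $d$ and $n$:*

*(a) If $d\ge3$ and the support of $K$ generates $\mathbb Z^d$, then $m_\star\ge1-C/\beta$.*

*(b) If $K_z\ge c|z|^{-s}$ for all $z\neq0$, with $s<2d$, then $m_\star\ge1-C\beta^{-1/4}$.*

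If $d\le2$ and $K_z\le C|z|^{-2d}$, then $m_\star=0$ by the Mermin–Wagner theorem in the form of [6]. So a ferromagnet with $K_z\asymp|z|^{-s}$, $s>d$, is magnetized at low temperature **if and only if $d\ge3$ or $s<2d$**.

Apart from Theorem 3(b), everything follows from one statement about ferromagnets that contain a rough, possibly damaged, copy of the lattice. We call nearest-neighbour pairs of a lattice *bonds*, and elements of $E$ *edges*.

A *$(\beta,D)$-frame* on $X\subset\mathbb Z^d$ consists of:

- a vertex $v_x\in V$ for each $x\in X$, not necessarily distinct;
- for each bond $e=xy$ in $X$, a self-avoiding path $\gamma_e$ from $v_x$ to $v_y$, made of at most $D$ edges, each with $J_f\ge\beta$.

We require that every edge lie on at most $D$ of these paths.

**Theorem 4.** *Let $d\ge3$ and let $\Lambda\subset\mathbb Z^d$ be a cube. Consider a possibly random ferromagnet with a $(\beta,D)$-frame on a possibly random set $X\subset\Lambda$. Assume $\mathbb P(A\cap X=\emptyset)\le\varepsilon^{|A|}$ for all nonempty $A\subset\Lambda$. Then for $x,y\in\Lambda$ and $0<\delta\le2$, under the joint law of these data and the spins,*

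$$\mathbb P\big(x,y\in X,\ |\sigma_{v_x}-\sigma_{v_y}|\le\delta\big)\ \ge\ 1-C_d\,\varepsilon-Ce^{-c\beta\delta^2}.$$

*Here $C_d$ depends only on $d$, and $c,C$ depend only on $d,n,D$.*

The proof uses the sign of the couplings. It does not settle the frustrated problem of [5], with an antialigning tail and $s>d+2$.

### 1.3 Method and credit

Given all spin components outside a coordinate plane, the angles in that plane form a ferromagnetic XY model. This conditioning is used in [14, 23]. The difficulty is that the XY couplings degenerate where the spins are nearly orthogonal to the plane, and nothing in an isotropic model prevents that.

We therefore use all coordinate planes at once, and induct on the scale. Suppose the spins are aligned to within $O(\delta)$ at one scale, outside a sparse set. At a scale $L$ times larger they are then aligned to within $O(L\delta)$. This is enough to find $n-1$ planes whose XY models are nondegenerate there. Those models restore the accuracy $O(\delta)$, with the same constant as before.

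The induction needs large-deviation bounds for the XY model that hold however degenerate the couplings are elsewhere. We obtain them by marking a sparse random set of plaquettes that contains the vortices. The marking is designed so that Gaussian bounds survive conditioning on it.

The mixture representation in Section 3 is due to Hartman and Watson [20]; such mixtures were used for XY models in [2]. Lemma 7 is a version of a classical Gaussian domination argument (compare [11]). Hierarchies of good blocks were used for group synchronization in [1], and averages over paths in [1, 16]. The block scheme for Theorem 3(b) follows Dyson [9].

## 2. Three elementary lemmas

A random subset $Y$ of a finite set is *$q$-sparse* if $\mathbb P(A\subset Y)\le q^{|A|}$ for every fixed nonempty $A$.

**Lemma 5.**

*(a) A union of $r$ sets, each $q$-sparse, is $rq^{1/r}$-sparse.*

*(b) Let $N(x)$ be fixed sets of size at most $R$, with each element belonging to at most $R'$ of them. If $Y$ is $q$-sparse, then $\{x:|N(x)\cap Y|\ge j\}$ is $2^Rq^{j/R'}$-sparse.*

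*Proof.* We may assume $q\le1$.

(a) There are $r^{|A|}$ ways to assign the points of $A$ to the $r$ sets. In each assignment, some set receives at least $|A|/r$ points.

(b) If $A$ lies in the set in question, then $Y\cap\bigcup_{x\in A}N(x)$ has at least $j|A|/R'$ elements. There are at most $2^{R|A|}$ possibilities for this intersection. ∎

Let $\mathcal P$ be the set of the $\binom n2$ coordinate planes of $\mathbb R^n$. We identify each plane with $\mathbb C$, and also write $P$ for the orthogonal projection onto the plane $P$.

**Lemma 6.** *For $u,v\in\mathbb R^n$,*

$$\sum_{P\in\mathcal P}\big(|Pu||Pv|-Pu\cdot Pv\big)\ge\tfrac14\big(|u||v|-u\cdot v\big).$$

*Proof.* By homogeneity, assume $|u|=|v|=1$. Put $a=u\cdot v$. Since $1-\cos\phi\ge\frac12\sin^2\phi$ and $|Pu||Pv|\le1$, the left side is at least

$$\tfrac12\sum_{i<j}(u^iv^j-u^jv^i)^2=\tfrac12(1-a^2).$$

This suffices when $a\ge-\frac12$. Otherwise, the left side is at least $-\sum_PPu\cdot Pv=-(n-1)a\ge\frac12$, which also suffices. ∎

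Orient the edges, and set $(\nabla\theta)_{uv}=\theta_v-\theta_u$. Let

$$\Gamma=\{\nabla\theta+2\pi j:\theta\in\mathbb R^V,\ j\in\mathbb Z^E\},\qquad 
\int_\Gamma\varphi:=\int_{[0,2\pi)^V}\sum_{j\in\mathbb Z^E}\varphi(\nabla\theta+2\pi j)\prod_u\frac{d\theta_u}{2\pi}.$$

For a Schwartz function $\varphi$ on $\mathbb R^E$, Poisson summation gives

$$\int_\Gamma\varphi=(2\pi)^{-|E|}\sum_{k\in\mathbb Z^E:\ \nabla^*k=0}\hat\varphi(k),\qquad \hat\varphi(k)=\int_{\mathbb R^E}\varphi(\eta)e^{-ik\cdot\eta}\,d\eta.\tag{1}$$

A function $\Psi$ on $\Gamma$ is *of positive type* if $\Psi(\eta)=\int e^{i\zeta\cdot\eta}\,\tau(d\zeta)$ for a finite positive measure $\tau$ on $\mathbb R^E$. Sums and products of such functions are again of positive type.

**Lemma 7.** *Let $Q$ be a positive definite quadratic form on $\mathbb R^E$, and let $\Psi$ be of positive type.*

*(a) $\int_\Gamma\Psi e^{-Q/2}\ge0$.*

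*(b) Suppose also that $\Psi\ge0$, and that $\eta\in\Gamma$ has law proportional to $\Psi e^{-Q/2}$. If a linear form $\ell$ satisfies $\ell^2\le vQ$ on $\mathbb R^E$, then $\mathbb P(\ell(\eta)\ge s)\le e^{-s^2/(2v)}$ for all $s>0$.*

*Proof.* For $a\in\mathbb R^E$, consider the Fourier transform of $e^{i\zeta\cdot\eta}e^{-Q(\eta-a)/2}$. It is positive when $a=0$, and its modulus does not depend on $a$. Applying (1) and integrating over $\zeta$ gives (a), and also

$$\Big|\int_\Gamma\Psi(\eta)\,e^{-Q(\eta-a)/2}\Big|\le\int_\Gamma\Psi e^{-Q/2}.$$

For (b), write $\ell=Q(a,\cdot)$, using the associated bilinear form. The hypothesis, evaluated at $a$, gives $Q(a)\le v$. Completing the square gives $\mathbb Ee^{\lambda\ell}\le e^{\lambda^2v/2}$ for all $\lambda$. Apply Markov's inequality with $\lambda=s/v$. ∎

## 3. The XY model in one plane

In Sections 3 and 4 we fix the ferromagnet, the set $X$, the frame, and a plane $P\in\mathcal P$. Until the last step of Section 5 we take

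$$d=3,\qquad \Lambda=\{0,\dots,L^H-1\}^3,\qquad L=1000,\qquad H\ge1 .$$

The constants $c,C>0$ depend only on $n$ and $D$, and may change from line to line. Put

$$r_*=\frac1{4\sqrt n},\qquad g=\frac{\beta r_*^2}{\pi^2D^2}.$$

We assume $g\ge4$, since otherwise Theorem 4 holds by increasing $C$.

### 3.1 A Gaussian representation

Write $P\sigma_u=r_ue^{i\theta_u}$; almost surely every $r_u$ is positive. Given the components $P^\perp\sigma$, the angles have density proportional to

$$\prod_{f=uv}e^{\kappa_f\cos(\theta_v-\theta_u)},\qquad\kappa_f=J_fr_ur_v .$$

We use the following theorem of Hartman and Watson [20]. For each $\kappa>0$ there is a probability measure $\nu_\kappa$ on $(0,\infty)$ such that

$$\frac{e^{\kappa\cos\phi}}{2\pi I_0(\kappa)}=\int p_t(\phi)\,\nu_\kappa(dt),\qquad p_t(\phi)=\sum_{j\in\mathbb Z}\frac{e^{-(\phi+2\pi j)^2/(2t)}}{\sqrt{2\pi t}} .\tag{2}$$

Here $I_0(\kappa)\ge1$ is the modified Bessel function.

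We need a tail bound for $\nu_\kappa$. Let $T=\pi^2/\kappa$. For $t\ge T$, the semigroup property gives

$$p_t(\pi)\ge\min p_T\ge(2\pi T)^{-1/2}e^{-\kappa/2}.$$

Taking $\phi=\pi$ in (2) gives $\nu_\kappa(t>T)\le\sqrt{\pi/(2\kappa)}\,e^{-\kappa/2}$. Using the trivial bound $1$ when $\kappa<\pi/2$, we obtain

$$\nu_\kappa(t>\pi^2/\kappa)\le3e^{-\kappa/2}.\tag{3}$$

By (2), we can enlarge the probability space with variables $t_f>0$ and $j_f\in\mathbb Z$, without changing the law of $\sigma$, as follows. Set $\eta=\nabla\theta+2\pi j$. Given $P^\perp\sigma$, the triple $(t,\theta,j)$ has law proportional to

$$e^{-Q(\eta)/2}\,d\theta\,\prod_f\frac{\nu_{\kappa_f}(dt_f)}{\sqrt{2\pi t_f}},\qquad Q(\eta)=\sum_f\frac{\eta_f^2}{t_f}.$$

Call an edge *slow* if $t_f>\pi^2/\kappa_f$.

We make this construction, and the marking below, for every plane. The auxiliary variables of different planes are taken conditionally independent given $\sigma$. When analysing one plane, we never condition on the auxiliary variables of another.

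**Lemma 8.** *In any ferromagnet, for all $\lambda,\beta,\delta>0$:*

*(a) the set of slow edges with $\kappa_f\ge\lambda$ is $3e^{-\lambda/2}$-sparse;*

*(b) the set of edges $f=uv$ with $J_f\ge\beta$ and $|\sigma_u-\sigma_v|>\delta$ is $Ce^{-c\beta\delta^2}$-sparse.*

*Proof.* (a) Condition on $P^\perp\sigma$. By (1), the density of $t$ with respect to $\prod_f\nu_{\kappa_f}$ is proportional to

$$\sum_{k:\ \nabla^*k=0}\exp\Big(-\tfrac12\sum_ft_fk_f^2\Big).$$

This is nonincreasing in each $t_f$. By Harris's inequality for product measures, an increasing event in $t$ is at most as likely as it is under $\prod_f\nu_{\kappa_f}$. Now apply (3).

(b) Put $\lambda=\beta\delta^2/(8|\mathcal P|)$. By Lemma 6, each edge in question satisfies $\kappa_f(1-\cos\eta_f)\ge\lambda$ in some plane. In that plane $\kappa_f\ge\lambda/2$. Moreover, since $\eta_f^2\ge2(1-\cos\eta_f)$, either $f$ is slow or

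$$\eta_f^2/t_f\ge2\lambda/\pi^2.\tag{4}$$

Part (a) handles the slow edges. For the others, fix $A\subset E$ and condition on $P^\perp\sigma$ and $t$. Apply Lemma 7(b), with $\Psi=1$ and $v=|A|$, to each of the $2^{|A|}$ forms $\sum_{f\in A}\pm\eta_f/\sqrt{t_f}$. This shows that the edges satisfying (4) form a $2e^{-\lambda/\pi^2}$-sparse set. Lemma 5(a) finishes the proof. ∎

### 3.2 Marking the vortices

For a bond $xy$ in $X$, let $\eta^0(x,y)$ be the oriented sum of $\eta$ along $\gamma_{xy}$. Thus

$$\eta^0(x,y)\equiv\theta_{v_y}-\theta_{v_x}\pmod{2\pi}.\tag{5}$$

Call the bond *strong* if $t_f\le\pi^2/(\beta r_*^2)$ for every $f\in\gamma_{xy}$. Cauchy–Schwarz and the definition of a frame give

$$\sum_{e\text{ strong}}\eta^0(e)^2\le Q(\eta)/g\qquad\text{for all }\eta\in\mathbb R^E.\tag{6}$$

A plaquette (unit square) $p$ is *strong* if its four bonds are strong. Its vorticity is

$$w_p=\frac1{2\pi}\sum_{e\in\partial p}\eta^0(e).$$

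This is a linear form on $\mathbb R^E$, and by (5) it takes integer values on $\Gamma$. Each bond lies in at most four plaquettes, so (6) gives $\sum_{p\text{ strong}}w_p^2\le4Q/(\pi^2g)$. Hence

$$Q':=Q-g\sum_{p\text{ strong}}w_p^2\ \ge\ Q/2 .\tag{7}$$

Let $\rho=\sum_{w\in\mathbb Z\setminus\{0\}}e^{-gw^2/2}$, so that $\rho\le3e^{-g/2}<1$. Define $h\ge0$ on $\mathbb Z$ by

$$e^{-gw^2/2}=(1-\rho)\mathbf 1_{w=0}+h(w).\tag{8}$$

Then $h(0)=\rho=\sum_{w\ne0}h(w)$, so the Fourier series of $h$ takes values in $[0,2\rho]$. Therefore each of the functions

$$h(w_p),\qquad 2\rho\mathbf 1_{w_p=0}-h(w_p),\qquad\mathbf 1_{w_p=0},\qquad e^{-gw_p^2/2}\tag{9}$$

is of positive type on $\Gamma$.

Given all the preceding variables, *mark* each strong plaquette independently, with probability $h(w_p)e^{gw_p^2/2}$. This probability equals $1$ when $w_p\ne0$. So **every unmarked strong plaquette has zero vorticity**.

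Let $\mathcal F$ be the $\sigma$-algebra generated by $P^\perp\sigma$, $t$ and the marks.

**Lemma 9.**

*(a) The set of marked plaquettes is $2\rho$-sparse.*

*(b) If $(a_e)$ are $\mathcal F$-measurable coefficients on the strong bonds, then for $s>0$,*

$$\mathbb P\Big(\sum_ea_e\eta^0(e)\ge s\ \Big|\ \mathcal F\Big)\le\exp\Big(-\frac{gs^2}{4\|a\|_2^2}\Big).$$

*Proof.* (a) Condition on $P^\perp\sigma$ and $t$. The probability that a set $A$ of strong plaquettes is entirely marked equals

$$\Big(\int_\Gamma e^{-Q/2}\Big)^{-1}\int_\Gamma e^{-Q'/2}\prod_{p\in A}h(w_p)\prod_{p\notin A,\ p\text{ strong}}e^{-gw_p^2/2}.$$

Replace the factors $h(w_p)$ by $2\rho\mathbf 1_{w_p=0}$, one at a time. By (9) and Lemma 7(a), no replacement decreases the integral. The pointwise inequality $\mathbf 1_{w=0}\le e^{-gw^2/2}$ then bounds the probability by $(2\rho)^{|A|}$.

(b) By (8), the law of $\eta$ given $\mathcal F$ is proportional to $\Psi e^{-Q'/2}$, where

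$$\Psi=\prod_{p\text{ marked}}h(w_p)\prod_{p\text{ strong, unmarked}}\mathbf 1_{w_p=0}.$$

This function is nonnegative and of positive type. By (6) and (7),

$$\Big(\sum_ea_e\eta^0(e)\Big)^2\le\frac{2\|a\|_2^2}{g}\,Q'.$$

Apply Lemma 7(b). ∎

Call a site $x\in X$ *open* if every bond $xy$ with $y\in X$ is strong and no marked plaquette contains $x$. The set $\mathcal O_0$ of open sites is $\mathcal F$-measurable. Bonds between open sites are strong. The sum of $\eta^0$ around any plaquette with four open corners is zero.

## 4. Averaging the angle over scales

### 4.1 Geometry

For $0\le k\le H$, let $\Lambda_k=\{0,\dots,L^{H-k}-1\}^3$. For $k\ge1$ and $B\in\Lambda_k$, define two subsets of $\Lambda_{k-1}$:

$$[B]=LB+\{0,\dots,L-1\}^3,\qquad B^+=\bigcup_{B'\in\Lambda_k:\ |B'-B|_\infty\le1}[B'] .$$

The set $B^+$ is a rectangular box with sides at most $3L$. Each site of $\Lambda_{k-1}$ lies in at most $27$ such boxes.

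A *slice of $B$ in direction $i$* is a set $\{b\in B^+:b_i=z\}$, where $z\in LB_i+\{0,\dots,L-1\}$. Given $Y\subset\Lambda_{k-1}$, let $S_i(B,Y)$ be the set of those $z$ whose slice is contained in $Y$. We say that $Y$ *supports* $B$ if

$$|S_i(B,Y)|\ge L/2\qquad\text{for }i=1,2,3 .$$

Let $W(B,Y)$ be the union of all slices of $B$ contained in $Y$. We need two facts.

**(G1)** If $Y$ supports $B$, any two sites of $W(B,Y)$ are joined within it by a path of length at most $18L$.

Indeed, each slice has graph diameter at most $6L$, and slices in different directions intersect. So at most three slices are needed.

**(G2)** If $Y$ supports two neighbours $B,B'$, then $W(B,Y)\cap W(B',Y)\neq\emptyset$.

For example, if $B'=B+e_1$, take $b\in[B']$ with $b_1\in S_1(B',Y)$ and $b_2\in S_2(B,Y)$.

### 4.2 Block angles

For $k\ge1$, let $\mathcal O_k\subset\Lambda_k$ be the set of sites supported by $\mathcal O_{k-1}$. These sets are $\mathcal F$-measurable. Put $\Theta^0(x)=\theta_{v_x}$.

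**Lemma 10.** *For $1\le k\le H$ there are angles $\Theta^k:\mathcal O_k\to\mathbb R/2\pi\mathbb Z$, and real antisymmetric functions $\eta^k$ on the bonds of $\mathcal O_k$, with the following properties.*

*(a) $\eta^k(B,B')\equiv\Theta^k(B')-\Theta^k(B)\pmod{2\pi}$.*

*(b) The sum of $\eta^k$ around any plaquette with four corners in $\mathcal O_k$ is zero.*

*(c) $\eta^k=T_k\eta^{k-1}$, where $T_k$ is an $\mathcal F$-measurable linear map with $\|T_k\|_{2\to2}^2\le1/8$.*

*(d) For $B\in\mathcal O_k$ and $b\in W(B,\mathcal O_{k-1})$,*

$$\Theta^k(B)-\Theta^{k-1}(b)\equiv\xi(b,B)\pmod{2\pi}.$$

*Here $\xi(b,B)$ is a linear combination of values of $\eta^{k-1}$ on bonds in $B^+$. Its coefficients are $\mathcal F$-measurable and have $\ell^1$-norm at most $21L$.*

*Proof.* Properties (a) and (b) hold for $k=0$. Assume them at level $k-1$.

For $B\in\mathcal O_k$, put $S(B)=\prod_{i=1}^3S_i(B,\mathcal O_{k-1})$. Write $[x\to y]$ for the sum of $\eta^{k-1}$ along the three straight segments

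$$x\to(y_1,x_2,x_3)\to(y_1,y_2,x_3)\to y .$$

Define

$$\eta^k(B,B')=\operatorname*{avg}_{x\in S(B),\,y\in S(B')}[x\to y],\qquad
\Theta^k(B)=\Theta^{k-1}(x_B)+\operatorname*{avg}_{y\in S(B)}[x_B\to y],$$

where $x_B$ is the lexicographically first point of $S(B)$.

*The definitions make sense, and (a) and (b) hold.* Let $\mathcal C\subset\mathcal O_k$ be a single site, the two ends of a bond, or the four corners of a plaquette. The box $R=\bigcup_{B\in\mathcal C}[B]$ is contained in $B^+$ for every $B\in\mathcal C$. Put

$$Z_i=\bigcup_{B\in\mathcal C}S_i(B,\mathcal O_{k-1}),\qquad Z=Z_1\times Z_2\times Z_3\subset R.$$

For each $z\in Z_i$, the set $\{b\in R:b_i=z\}$ lies in $\mathcal O_{k-1}$. So every axis-parallel segment, and every filled axis-parallel rectangle, with corners in $Z$ lies in $\mathcal O_{k-1}$. In particular, $[x\to y]$ is defined for $x,y\in Z$.

By (b) at level $k-1$, the sum of $\eta^{k-1}$ around each such rectangle vanishes. The set $Z$ is itself a rectangular grid, and its cycles are generated by these rectangles. Hence there is $\psi:Z\to\mathbb R$ with

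$$[x\to y]=\psi(y)-\psi(x)\qquad\text{for all }x,y\in Z.$$

By (a) at level $k-1$, the difference $\Theta^{k-1}-\psi$ equals a constant $\alpha$ modulo $2\pi$ on $Z$. Writing $\bar\psi(B)$ for the average of $\psi$ over $S(B)$, we have, within $\mathcal C$,

$$\Theta^k(B)\equiv\alpha+\bar\psi(B),\qquad\eta^k(B,B')=\bar\psi(B')-\bar\psi(B).$$

This proves antisymmetry, (a) and (b).

*Property (c).* Define $T_k$ by the formula for $\eta^k$, using one orientation of each bond. Choose $x\in S(B)$ and $y\in S(B')$ uniformly and independently. Their six coordinates are independent, and each is uniform on at least $L/2$ values.

The path from $x$ to $y$ uses a given bond only if two specified coordinates take specified values. This has probability at most $4/L^2$. The path has length at most $4L$. So the row of $T_k$ indexed by $BB'$ has squared $\ell^2$-norm at most $16/L$.

That row is supported on bonds in $[B]\cup[B']$, and a bond lies in at most six such sets. By Cauchy–Schwarz, $\|T_k\|^2\le96/L\le1/8$.

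*Property (d).* By (G1), join $b$ to $x_B$ within $W(B,\mathcal O_{k-1})$ by a path of length at most $18L$, chosen by a fixed rule. Let $\xi(b,B)$ be the sum of $\eta^{k-1}$ along this path, plus $\operatorname{avg}_{y\in S(B)}[x_B\to y]$. The paths in the last average have length at most $3L$. ∎

Fix $\delta>0$. For $k\ge1$, call $B\in\Lambda_k$ *faulty* if $B\in\mathcal O_k$ and

$$|\xi(b,B)|>2^{-k}\delta\qquad\text{for some }b\in W(B,\mathcal O_{k-1}).$$

**Lemma 11.** *The set of faulty sites of $\Lambda_k$ is $C\exp(-c\beta\delta^22^k)$-sparse.*

*Proof.* Condition on $\mathcal F$, and let $A\subset\mathcal O_k$ be nonempty. If every site of $A$ is faulty, then for some choice of sites $b_B$ and signs,

$$\ell:=\sum_{B\in A}\pm\,\xi(b_B,B)\ge2^{-k}\delta|A| .$$

There are at most $(54L^3)^{|A|}$ such choices. Fix one.

As a combination of values of $\eta^{k-1}$, the form $\ell$ has coefficients of squared $\ell^2$-norm at most $27(21L)^2|A|$. This follows from Lemma 10(d) and the bounded overlap of the boxes $B^+$. By Lemma 10(c), its coefficients as a combination of values of $\eta^0$ have squared norm at most $8^{1-k}\cdot27(21L)^2|A|$.

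Lemma 9(b) now bounds the probability for this choice by $\exp(-c\beta\delta^22^k|A|)$. Sum over the choices. ∎

## 5. All planes together: proof of Theorem 4

We now display the dependence on the plane, writing $\mathcal O^P_k$ and $\Theta^k_P$. Put $s_x=\sigma_{v_x}$, and fix

$$0<\delta\le\delta_0:=\frac{r_*}{40Ln}.$$

Let $\mathcal G_0$ be the set of $x\in X$ satisfying the following three conditions.

1. Every edge $uv$ on a path $\gamma_e$ with $e\ni x$ has $|\sigma_u-\sigma_v|\le\delta/D$.
2. In no plane is one of these edges slow with $\kappa_f\ge\beta r_*^2$.
3. In no plane does $x$ belong to a marked plaquette.

Neighbours $x,y\in\mathcal G_0$ satisfy $|s_x-s_y|\le\delta$. Moreover,

$$x\in\mathcal G_0\ \text{ and }\ |Ps_x|\ge2r_*\quad\Longrightarrow\quad x\in\mathcal O_0^P.\tag{10}$$

To see this, note that condition 1 gives $r_u\ge r_*$ along all the paths at $x$. Their edges therefore have $\kappa_f\ge\beta r_*^2$, and by condition 2 they are not slow. So the bonds of $X$ at $x$ are strong, and condition 3 gives (10).

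For $k\ge1$, let $\mathcal G_k$ be the set of sites of $\Lambda_k$ that are supported by $\mathcal G_{k-1}$ and are not faulty in any plane. Define nonempty subsets of $\mathcal G_0$ recursively:

$$U(x)=\{x\}\quad(x\in\mathcal G_0),\qquad U(B)=\bigcup_{b\in W(B,\mathcal G_{k-1})}U(b)\quad(B\in\mathcal G_k).$$

The next lemma is deterministic. Its point is that the bound in (b) does not depend on $k$.

**Lemma 12.** *Let $B\in\mathcal G_k$.*

*(a) Suppose $|Ps_x|\ge2r_*$ for all $x\in U(B)$. Then $B\in\mathcal O_k^P$. Moreover, for every $x\in U(B)$, the distance on the circle between $\Theta_P^k(B)$ and $\arg Ps_x$ is at most $(1-2^{-k})\delta$.*

*(b) $|s_x-s_y|\le3n\delta$ for all $x,y\in U(B)$.*

*Proof.* (a) For $k=0$ this is (10). Let $k\ge1$. Each $b\in W(B,\mathcal G_{k-1})$ has $U(b)\subset U(B)$, so $b\in\mathcal O^P_{k-1}$ by induction. Thus every slice of $B$ contained in $\mathcal G_{k-1}$ is contained in $\mathcal O_{k-1}^P$. It follows that

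$$B\in\mathcal O_k^P,\qquad W(B,\mathcal G_{k-1})\subset W(B,\mathcal O^P_{k-1}).$$

Since $B$ is not faulty, $\Theta^k_P(B)$ is within $2^{-k}\delta$ of $\Theta_P^{k-1}(b)$ for each such $b$. The induction hypothesis and the triangle inequality finish the proof of (a).

(b) The case $k=0$ is trivial. Assume the claim at level $k-1$.

*A crude bound.* Let $b,b'$ be neighbours in $\mathcal G_{k-1}$. If $k=1$, their spins differ by at most $\delta$. If $k\ge2$, then $U(b)\cap U(b')\ne\emptyset$ by (G2). Chaining along the paths of (G1), we get

$$|s_x-s_z|\le(18L+1)(3n+1)\delta\le2r_*\qquad\text{for all }x,z\in U(B).\tag{11}$$

*The improvement.* Fix $x,y\in U(B)$, and choose a coordinate $i$ with $|s_x^i|\ge n^{-1/2}=4r_*$. By (11), $|s_z^i|\ge2r_*$ for all $z\in U(B)$. So part (a) applies to each coordinate plane containing the $i$-th axis. In each of these planes, the angles of $s_x$ and $s_y$ differ by at most $2\delta$. Hence

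$$|s_x^is_y^j-s_x^js_y^i|\le2\delta\qquad\text{for every }j,$$

and therefore $|s_y-(s_y^i/s_x^i)s_x|\le2n\delta$.

The angle $\phi$ between $s_x$ and $s_y$ thus satisfies $\sin\phi\le2n\delta$. It is acute by (11). So $|s_x-s_y|\le\sqrt2\sin\phi\le3n\delta$. ∎

From here on, probabilities include the randomness of the ferromagnet and the frame.

**Lemma 13.** *There are $c_1,C_1>0$, depending only on $n$ and $D$, such that the following holds. Put $q=\varepsilon+C_1e^{-c_1\beta\delta^2}$. If $q\le2^{-27L^3}$, then $\Lambda_k\setminus\mathcal G_k$ is $q^{2^k}$-sparse for every $k$.*

*Proof.* Given the ferromagnet and the frame, Lemmas 5, 8 and 9(a) show that $X\setminus\mathcal G_0$ is $q'$-sparse, with $q'=Ce^{-c\beta\delta^2}$. Summing over the possible values $A'$ of $A\setminus X$,

$$\mathbb P(A\cap\mathcal G_0=\emptyset)\le\sum_{A'\subset A}\varepsilon^{|A'|}(q')^{|A\setminus A'|}=(\varepsilon+q')^{|A|}.$$

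This proves the case $k=0$, for large $C_1$ and small $c_1$.

Write $q_k=q^{2^k}$, and assume the claim for $k-1$. A site of $\Lambda_k\setminus\mathcal G_k$ is of one of two kinds.

*It is faulty in some plane.* By Lemmas 11 and 5(a), these sites form a $C\exp(-c\beta\delta^22^k)$-sparse set. We can choose $C_1$ and $c_1$, independently of $k$, so that this parameter is at most $q_k^2/4$.

*It is not supported by $\mathcal G_{k-1}$.* Such a site $B$ has $|B^+\setminus\mathcal G_{k-1}|\ge L/2$. By Lemma 5(b), these sites form a sparse set with parameter

$$2^{27L^3}q_{k-1}^{L/54}\le q_{k-1}^{17}\le q_k^2/4 .$$

By Lemma 5(a), the union of the two sets is $q_k$-sparse. ∎

**Proof of Theorem 4.** First keep $\Lambda=\{0,\dots,L^H-1\}^3$ and $\delta\le\delta_0$. For $x\in\Lambda$, define $B_0=x,B_1,\dots,B_H$ by $B_{k-1}\in[B_k]$. The last of these is the unique site of $\Lambda_H$.

Suppose that $B_H\in\mathcal G_H$, and that $B_k^+\subset\mathcal G_{k-1}$ for $1\le k\le H$. Then $B_{k-1}\in W(B_k,\mathcal G_{k-1})$ for each $k$, so $x\in U(B_H)$. If $q\le2^{-27L^3}$, Lemma 13 shows that these conditions fail with probability at most

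$$27L^3\sum_{k\ge0}q^{2^k}\le54L^3q .$$

Apply this to both $x$ and $y$, and use Lemma 12(b). We obtain

$$\mathbb P\big(x,y\in X,\ |s_x-s_y|\le3n\delta\big)\ge1-C_0\big(\varepsilon+C_1e^{-c_1\beta\delta^2}\big),\tag{12}$$

with the absolute constant $C_0=2^{27L^3}$. If $q>2^{-27L^3}$, then (12) is trivial.

Now let $\Lambda\subset\mathbb Z^d$ be any cube, with $N$ sites per side, and let $0<\delta\le2$.

If $N\ge L$, choose $H\ge1$ with $L^H\le N<L^{H+1}$. We can go from $x$ to $y$ in at most $2dL$ axis-parallel steps of length less than $L^H$. Each step lies in a three-dimensional cube of side $L^H$ inside $\Lambda$, and the frame restricts to that cube. Apply (12) to each step, with $\delta$ replaced by $\min\{\delta_0,\delta/(6ndL)\}$. This quantity is at least a constant times $\delta$. A union bound proves the theorem.

If $N<L$, use at most $dL$ unit steps. Apply $\mathbb P(z\notin X)\le\varepsilon$ at each site visited, and Lemma 8(b) to each edge of the corresponding paths. ∎

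## 6. Proofs of Theorems 1–3

We first explain how to handle boundary conditions. For a finite $\Delta\subset\mathbb Z^d$, collapse $\Delta^c$ to one vertex $\partial$, with couplings $J_{x\partial}=\sum_{y\notin\Delta}J_{xy}$. Conditioning this finite ferromagnet on $\sigma_\partial=\hat e$ gives the measure $\langle\cdot\rangle_\Delta^{\hat e}$ with constant boundary condition $\hat e$. By rotation invariance,

$$\langle\sigma_x\cdot\hat e\rangle^{\hat e}_\Delta=\langle\sigma_x\cdot\sigma_\partial\rangle.\tag{13}$$

When $\sum_yJ_{xy}<\infty$ for each $x$, the finite-volume measures depend continuously on the boundary condition. Subsequential weak limits as $\Delta\uparrow\mathbb Z^d$ are then Gibbs measures.

### Proof of Theorem 1

(a) Apply Theorem 4 with $X=\Lambda$, $v_x=x$, $D=1$ and $\varepsilon=0$. The second inequality follows from

$$1-\langle\sigma_x\cdot\sigma_y\rangle=\int_0^2\delta\,\mu(|\sigma_x-\sigma_y|>\delta)\,d\delta .$$

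(b) Take a cube $\Lambda$ strictly containing $\Delta$. Set $v_x=x$ on $\Delta$, and $v_x=\partial$ elsewhere. This gives a $(\beta,2d)$-frame on $\Lambda$. Theorem 4, with $y\notin\Delta$, and (13) give $\langle\sigma_x\cdot\hat e\rangle_\Delta^{\hat e}\ge1-C/\beta$ for all $x\in\Delta$. Pass to a subsequential limit. ∎

### Proof of Theorem 2

The function $M_\beta$ is measurable, since it is the decreasing limit, as $\Delta\uparrow\mathbb Z^d$, of the maximum of $|\langle\sigma_0\rangle_\Delta|$ over boundary conditions. It vanishes when the cluster of positive couplings at $0$ is finite. Hence $\mathbb EM_\beta\le\vartheta(p_+)$.

For the lower bound, choose $a>0$ with $p:=\mathbb P(\omega_e\ge a)>p_c$. From now on, clusters refer to the percolation $\{e:\omega_e\ge a\}$.

Call the box $R_x=Nx+[-N,N]^d$ *regular* if the configuration inside it has a cluster crossing it in every direction, and no other cluster of $\ell^\infty$-diameter at least $N$. We use the standard fact that, for $p>p_c$, the probability of being regular tends to $1$ as $N\to\infty$ [18, Section 7.4].

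Let $X=\{x:R_x\text{ is regular}\}$. Distinct boxes whose indices agree modulo $3$ are disjoint. Given $\varepsilon>0$, we can therefore fix $N$ so that

$$\mathbb P(A\cap X=\emptyset)\le\mathbb P(0\notin X)^{|A|/3^d}\le\varepsilon^{|A|}\qquad\text{for all finite }A.$$

The crossing clusters of two neighbouring regular boxes meet. Indeed, one of them contains a path across the overlap of the boxes, and that path has diameter at least $N$.

Choose $v_x$ in the crossing cluster of $R_x$, taking $v_x=Nx$ whenever possible. For neighbours $x,y\in X$, join $v_x$ to $v_y$ through these clusters, inside $R_x\cup R_y$. Now collapse $\Delta^c$ and erase loops. This gives an $(a\beta,D)$-frame, with $D$ depending only on $N$ and $d$.

Let $I$ be the event that $0$ lies in an infinite cluster. On $I\cap\{0\in X\}$ we have $v_0=0$. Choose $y$ with $R_y\cap\Delta=\emptyset$, so that $v_y=\partial$ whenever $y\in X$. Theorem 4, in a cube containing $0$ and $y$, and (13) give

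$$\mathbb E\big[\mathbf 1_I\langle\sigma_0\cdot\hat e\rangle^{\hat e}_\Delta\big]\ge\vartheta(p)-\frac{\delta^2}2-2C_d\,\varepsilon-2Ce^{-ca\beta\delta^2},$$

uniformly in $\Delta\ni0$.

We have $M_\beta\ge\mathbf 1_I\limsup_\Delta\langle\sigma_0\cdot\hat e\rangle_\Delta^{\hat e}$ along increasing cubes. By the reverse Fatou lemma, $\mathbb EM_\beta$ satisfies the same lower bound.

Let $\beta\to\infty$, and then $\delta,\varepsilon\to0$. Here it matters that $C_d$ does not depend on $D$. Finally let $a\downarrow0$, and use the continuity of $\vartheta$ on $(p_c,1]$ [18, Section 8.3]. This proves the limit.

For large $\beta$ we thus have $\mathbb P(M_\beta>0)>0$. The event that some translate of $\omega$ has $M_\beta>0$ is translation invariant, so it has probability one. ∎

### Proof of Theorem 3

Use free boundary conditions in a cube $\Lambda$, and write $m_B=|B|^{-1}\sum_{x\in B}\sigma_x$. Since $K$ is summable, the pressure $F$ does not depend on boundary conditions, and

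$$F(h)-F(0)=\lim_\Lambda\frac1{|\Lambda|}\log\big\langle e^{h|\Lambda|m_\Lambda\cdot\hat e}\big\rangle .$$

Given $|m_\Lambda|>0$, the direction of $m_\Lambda$ is uniform. Restrict this direction to a small cap around $\hat e$ and apply Jensen's inequality. For $h>0$ and $0<\alpha<1$, this gives

$$\big\langle e^{h|\Lambda|m_\Lambda\cdot\hat e}\big\rangle\ge c_\alpha\exp\big(\alpha h|\Lambda|\langle|m_\Lambda|\rangle\big).$$

Hence

$$m_\star\ge\limsup_\Lambda\,\langle|m_\Lambda|\rangle.\tag{14}$$

(a) For each $i$, fix a self-avoiding path from $0$ to $e_i$ with steps in the support of $K$. The translates of these paths form a $(c\beta,D)$-frame on the cube obtained from $\Lambda$ by removing a boundary layer of fixed width. By Theorem 4,

$$\langle|m_\Lambda|\rangle\ge\langle|m_\Lambda|^2\rangle\ge1-C/\beta-o(1).$$

Now apply (14).

(b) Let the side of $\Lambda$ be a power of $2$. Let $B\neq B'$ be dyadic subcubes of side $2^k$ with the same parent. For $x\in B$ and $y\in B'$ we have

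$$J_{xy}\ge\beta_k/|B|^2,\qquad\text{where }\beta_k=c\beta2^{k(2d-s)}.$$

We may assume $\beta_0\ge1$.

Fix a plane $P$, condition on $P^\perp\sigma$, and put $w=(Pm_B)\overline{(Pm_{B'})}\in\mathbb C$. The conditional weight is $e^{\beta_k\operatorname{Re}w}$ times a ferromagnetic XY weight. Expanding both factors in powers of the $e^{\pm i\theta_x}$ writes the partition function as a sum of nonnegative terms. Replacing $w$ by $e^{i\phi}w$ multiplies each term by a phase. Therefore

$$\big\langle\exp\big(\beta_k\operatorname{Re}[(e^{i\phi}-1)w]\big)\big\rangle\le1\qquad\text{for every }\phi.$$

Sum this over $\lceil\beta_k\rceil$ equally spaced angles $\phi$. Since $|w|\le1$, one of these angles satisfies $\operatorname{Re}(e^{i\phi}w)\ge|w|-\pi/\beta_k$. Thus

$$\big\langle e^{\beta_k(|w|-\operatorname{Re}w)}\big\rangle\le e^\pi\lceil\beta_k\rceil .$$

Jensen's inequality, summation over the planes and Lemma 6 give

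$$\big\langle|m_B||m_{B'}|-m_B\cdot m_{B'}\big\rangle\le C\beta_k^{-1/2}.$$

Let $\hat B$ be the parent, and let $\bar m$ be the average of $|m_B|$ over its $2^d$ children. Since $\bar m\ge|m_{\hat B}|$,

$$(\bar m-|m_{\hat B}|)^2\le\bar m^2-|m_{\hat B}|^2=4^{-d}\sum_{B,B'}\big(|m_B||m_{B'}|-m_B\cdot m_{B'}\big).$$

Hence $\langle|m_{\hat B}|\rangle\ge\langle\bar m\rangle-C\beta_k^{-1/4}$. Single sites have $|m_B|=1$, so iteration gives

$$\langle|m_\Lambda|\rangle\ge1-C\sum_{k\ge0}\beta_k^{-1/4}\ge1-C\beta^{-1/4}.$$

Inequality (14) completes the proof. ∎
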